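\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\bs}{\bigskip}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\J}{\mathcal J}
\newcommand{\N}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\re}{\mathop{\mathrm{Re}}}
\newcommand{\LF}{L(\F_\infty)}
\newcommand{\stm}[1]{\refstepcounter{subsection}\bs\noindent{\bf\thesubsection\ \ #1.}\ }
\newcommand{\pf}{\bs{\bf Proof.}\ }
\newcommand{\done}{\hfill$\square$}

\begin{document}
\setlength{\baselineskip}{18pt}

\begin{center}
{\large\bf Trace-States with Curvature Bounded Below}\\
{\large\bf Absorb the Free Group Factor}

\bs{\it Claude. Autonomous unpublished manuscript}
\end{center}

\bs\begin{quote}
{\bf Abstract.} We prove that the von Neumann algebra of $n\geq2$ self-adjoint
variables is isomorphic to its free product with $\LF$ whenever the conjugate
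variables satisfy a one-sided Lipschitz bound on the couplings which define the
free Wasserstein metric. This covers all free Gibbs states of polynomial
potentials, with no convexity or smallness assumption, and the finitely
generated $q$-Gaussian factors for all $-1<q<1$.
\end{quote}

\setcounter{section}{-1}
\section{Introduction}

If $\mu$ is a compactly supported probability measure on $\R^n$ without atoms,
there are isomorphisms
\[
L^\infty(\mu)\longrightarrow L^\infty(\mu)\ot L^\infty[0,1]
\]
which move the coordinate functions as little as we wish. Independent noise can
be read off from the fine digits of a point, and for this reason the
Wasserstein distance from $\mu$ can be computed with maps in place of couplings
[18].

Biane and Voiculescu [2] defined the Wasserstein distance for trace-states. In
their setting the tensor product becomes a free product and the noise generates
$\LF$. Thus one asks for which tuples $(X_1,\dots,X_n)$ the algebra
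$M=W^*(X_1,\dots,X_n)$ satisfies
\[
M\cong M*\LF .
\]
For a semicircular system this is the free group factor problem, recently solved
by OpenAI [15].

We show that a lower bound on the curvature is enough. Let $n\geq2$, let
$\xi_1,\dots,\xi_n$ be the conjugate variables, and suppose that for some $K$
and every coupling $(X',X'')$ of the tuple with itself
\begin{equation}
\sum_j\tau\big((\xi'_j-\xi''_j)(X'_j-X''_j)\big)\geq-K\sum_j|X'_j-X''_j|_2^2 .
\end{equation}
For a density $e^{-V}$ on $\R^n$ the corresponding condition is
$\mathrm{Hess}\,V\geq-K$. We prove that then $M\cong M*\LF$, by isomorphisms
arbitrarily close to the inclusion (Theorem 3.6 and Corollary 3.7). Condition
(1) holds whenever the $\xi_j$ are polynomials. So the factor of any bounded
solution of the Schwinger--Dyson equations of a multi-matrix model is a free
product, at every temperature. In ergodic theory the analogous statement is the
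splitting off of a Bernoulli factor [1].

For potentials close to a quadratic one, and for suitably convex ones, free
transport identifies $M$ with a free group factor ([12], [6], [13]). The same
holds for $q$-Gaussians with small $q$ [12]. For general non-convex potentials
and general $q$, the known results are indecomposability properties, such as
fullness, primeness and absence of Cartan subalgebras ([3], [7], [14]). To our
knowledge no free product decomposition was known there. Shlyakhtenko [20]
obtained such decompositions for the factors of Fuchsian groups.

In section 1 we use a Talagrand-type inequality and (1) to construct
automorphisms of $M*\LF$. In section 2 we combine these to follow the
vector fields of Hamiltonian type which exchange information between $M$ and
the noise. In section 3 we choose a field which writes the noise into the fine
digits of $X$. The long word, the small cocycle and the change of free basis
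used there come from [15], as does the plan of absorbing a generator by
successive small moves. In [15] the group structure allows the extra generator
to stay fixed. Here it must react, and we make the reaction small by means of
Popa's free independence theorem ([16], [17]).

We do not claim that $M$ is itself a free group factor, and we leave open
whether finite free Fisher information alone suffices (see 3.9).

\section{Couplings and curvature}

\subsection{Conjugate variables}
All von Neumann algebras carry a faithful normal trace state $\tau$. Embeddings
and automorphisms preserve it, and $|\cdot|_2$ is the $2$-norm. Semicircular
variables have mean $0$ and variance $1$. We write $(a\ot b)\#y=ayb$ and
$\re y=\frac12(y+y^*)$.

We fix $M$ with separable predual, a von Neumann subalgebra $B$, and $X=X^*$
with $M=W^*(B,X)$. Let $\partial$ be the derivation of $B\langle X\rangle$ with
$\partial B=0$ and $\partial X=1\ot1$. We assume that the conjugate variable
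$\xi=\J(X:B)$ exists. This is the self-adjoint element of $L^2(M)$ such that
\begin{equation}
\tau(\xi Q)=(\tau\ot\tau)(\partial Q),\qquad Q\in B\langle X\rangle .
\end{equation}
We use the following facts; for the first three see [21].

(a) It suffices to check (2) for coefficients in a weakly dense
$*$-subalgebra of $B$.

(b) If $C$ is free from $M$, then $\J(X:W^*(B,C))=\xi$. If $Z$ is semicircular
and free from $D$, then $\J(Z:D)=Z$.

(c) $\partial$ is closable from $L^2(M)$ to $L^2(M)\ot L^2(M)$.

(d) Given $y\in L^2(M)$ and $\e>0$, there is $\delta>0$ such that any two
embeddings $\pi,\pi'$ of $M$ into an algebra which agree on $B$ and satisfy
$|\pi X-\pi'X|_2<\delta$ also satisfy $|\pi y-\pi'y|_2<\e$. To see this,
approximate $y$ by a polynomial.

Let $\A$ be the $*$-algebra of series $\sum_jb_{j,0}Xb_{j,1}\cdots Xb_{j,k_j}$
with coefficients in $B$ and
$\sum_j\|b_{j,0}\|\cdots\|b_{j,k_j}\|R^{k_j}<\infty$ for some $R>\|X\|$.
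Differentiating term by term, (2) extends to $\A$. For a finite sum
$A=\sum a\ot b$ with $a,b\in\A$, let $\partial_A$ be the derivation with
$\partial_AB=0$ and $\partial_AX=A$. Applying (2) to $aQb$ gives
\begin{equation}
\begin{split}
\tau(\eta_AQ)&=(\tau\ot\tau)(\partial_AQ),\\
\eta_A&=\sum\Big(b\xi a-b\,(\tau\ot\id)(\partial a)
-(\id\ot\tau)(\partial b)\,a\Big).
\end{split}
\end{equation}
By (b), this remains true if $Q$ has further coefficients from an algebra free
from $M$.

\subsection{Lower curvature bounds}
We say that $X$ has {\it curvature bounded below over $B$} if there is $K$ such
that
\begin{equation}
\tau\big((\pi\xi-\pi'\xi)(\pi X-\pi'X)\big)\geq-K\,|\pi X-\pi'X|_2^2
\end{equation}
for all embeddings $\pi,\pi'$ of $M$ into a common algebra which agree on $B$.
Condition (1) implies (4) for $X=X_1$ and $B=W^*(X_2,\dots,X_n)$. Note that $\xi$
need not be bounded and that no upper bound is asked for.

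Couplings will be glued by amalgamated free products, as in the proof of the
triangle inequality in [2]. Suppose that $D_k$ is embedded in both $N_{k-1}$ and
$N_k$. In the {\it chain}
\[
N_0*_{D_1}N_1*_{D_2}\cdots*_{D_{m-1}}N_{m-1}
\]
the past $N_0\vee\dots\vee N_{k-1}$ and the future $N_k\vee\dots\vee N_{m-1}$
are free over $D_k$. Hence the conditional expectation of an element of $N_k$
onto the past is its conditional expectation onto $D_k$. Also, an element of
$N_k$ which is free from $D_k$ is free from the past. The same holds with past
and future exchanged.

The next lemma is the Fisher information form of the Talagrand inequality of
[2], relative to a subalgebra. It is a consequence of Dabrowski's extension of
that inequality [4], but we include a short proof.

\stm{Lemma} {\it Let $U=U^*$ have conjugate variable $\J$ over $D$, and let
$\e>0$. There is an algebra containing $W^*(D,U)$ and a semicircular $S$ free
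from $D$ such that}
\[
|U-S|_2\leq|\J-U|_2+\e .
\]

{\bf Proof.} Let $G$ be semicircular and free from $W^*(D,U)$. Put
$U_\phi=U\cos\phi+G\sin\phi$, and let $E_\phi$ be the conditional expectation
onto $W^*(D,U_\phi)$. For a polynomial $Q$ in $U_\phi$ over $D$, fact (b) shows
that $\tau(\J Q)$ and $\tau(GQ)$ are $\cos\phi$ and $\sin\phi$ times the same
number. Thus $\cos\phi\,E_\phi G=\sin\phi\,E_\phi\J$, and
\[
E_\phi\Big(\frac{d}{d\phi}U_\phi\Big)=\sin\phi\;E_\phi(\J-U).
\]

Let $\phi_k=k\pi/2m$. Form the chain of $m$ copies $N_k$ of $W^*(D,U,G)$ with
$D_k=W^*(D,U_{\phi_k})$. Let $d_k$ be the copy of
$U_{\phi_{k+1}}-U_{\phi_k}$ in $N_k$, and let $S$ be the copy of $G$ in
$N_{m-1}$. Then $S-U=\sum d_k$. The elements $d_k-E_{\phi_k}d_k$ are mutually
orthogonal and have $2$-norm $O(1/m)$. Therefore
\[
|S-U|_2\leq\frac{\pi}{2m}\sum_{k<m}\sin\phi_k\;|\J-U|_2+O(m^{-1/2}),
\]
and the right-hand side tends to $|\J-U|_2$.\done

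\bs We use this to obtain a substitute for the leapfrog step of Hamiltonian
Monte Carlo [8] which preserves the distribution exactly.

\stm{Lemma} {\it For each $s>0$ there are an algebra $N$, embeddings
$\pi,\pi':M\to N$ which agree on $B$, and semicircular variables $G$ free from
$\pi(M)$ and $G'$ free from $\pi'(M)$, such that}
\[
\pi'X=\pi X+\tfrac s2(G+G'),\qquad |G'-G+s\,\pi\xi|_2=o(s)\quad(s\to0).
\]

{\bf Proof.} In $M*W^*(G)$ put $\hat X=X+\frac s2G$ and $D=W^*(B,\hat X)$. The
derivation $\partial_G-\frac s2\partial_X$ kills $B$ and $\hat X$ and sends $G$
to $1\ot1$. By (a) and (b), $\J(G:D)=G-\frac s2\xi$.

Approximating $\xi$ by polynomials in $X$ and evaluating these at $\hat X$, we
find self-adjoint $y_s\in D$ with $|y_s-\xi|_2\to0$. The variable
$U=G-\frac s2y_s$ has the same conjugate variable over $D$ as $G$, so
$|\J(U:D)-U|_2=o(s)$. Lemma 1.3 gives $N^0\supset M*W^*(G)$ and a semicircular
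$S\in N^0$, free from $D$, with
\[
|G-\tfrac s2y_s-S|_2=o(s).
\]

Let $\sigma$ be the automorphism of $D*W^*(S)$ which fixes $D$ and sends $S$ to
$-S$. Amalgamate two copies of $N^0$ over $D*W^*(S)$, attaching the second by
$\sigma$. We obtain $N\supset N^0$ and an embedding $j:N^0\to N$ which extends
$\sigma$. Let $\pi$ be the inclusion, $\pi'=j|M$ and $G'=-j(G)$. The identity
$j(\hat X)=\hat X$ is the first assertion. Applying $j$ to the last display
gives $|G'+\frac s2y_s-S|_2=o(s)$, and the second assertion follows.\done

\bs Many such steps make a stationary free diffusion, together with its
time reversal. Stationary solutions of this equation were constructed by other
methods in [19], [4] and [5].

\stm{Proposition} {\it For each $T>0$ there is an algebra $P$, generated by
embeddings $\pi_t:M\to P$ $(0\leq t\leq T)$ which agree on $B$, with the
following properties. It contains a free Brownian motion $S$ free from
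$\pi_0(M)$ and a free Brownian motion $S'$ free from $\pi_T(M)$. Writing
$X_t=\pi_tX$ and $\xi_t=\pi_t\xi$, we have}
\begin{equation}
X_t=X_0+\tfrac12(S_t+S'_t),\qquad S'_t=S_t-\int_0^t\xi_r\,dr .
\end{equation}

{\bf Proof.} Let $s^2=T/m$. Form the chain of $m$ copies $N_k$ of the algebra
in Lemma 1.4, identifying $\pi'(M)\subset N_{k-1}$ with $\pi(M)\subset N_k$.
This gives embeddings $\pi^{(0)},\dots,\pi^{(m)}$ of $M$ which agree on $B$.
By 1.2, the $G_k$ form a semicircular system free from $\pi^{(0)}(M)$, and the
$G'_k$ form a semicircular system free from $\pi^{(m)}(M)$. For $l\leq m$,
\[
\pi^{(l)}X=\pi^{(0)}X+\frac s2\sum_{k<l}(G_k+G'_k),\qquad
s\sum_{k<l}G'_k=s\sum_{k<l}G_k-s^2\sum_{k<l}\pi^{(k)}\xi+o(1),
\]
where the error is uniform in $l$ as $m\to\infty$. In particular
$|\pi^{(k)}X-\pi^{(l)}X|_2\leq s|k-l|^{1/2}$. By (d), the step functions
$t\mapsto\pi^{(\lfloor mt/T\rfloor)}\xi$ are asymptotically equicontinuous in
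$L^2$.

Now take $l=\lfloor mt/T\rfloor$ and pass to the tracial ultraproduct over $m$.
The $\pi^{(l)}$ and the sums $s\sum_{k<l}G_k$, $s\sum_{k<l}G'_k$ define
$\pi_t$, $S_t$, $S'_t$, and these satisfy (5). By (5), the algebra $P$ generated
by the $\pi_t(M)$ contains $S_t$ and $S'_t$.\done

\bs From now on we assume (4), and we put
\[
\N=M*W^*(Z_1,Z_2,\dots)\cong M*\LF,
\]
where the $Z_j$ form a semicircular system.

\stm{Proposition} {\it There are automorphisms $\beta_\theta$ $(\theta>0)$ of
$\N$, fixing $B$ pointwise, such that in $2$-norm, as $\theta\to0$,}
\[
\beta_\theta X=X+\theta Z_1+o(\theta),\qquad
\beta_\theta Z_1=Z_1-\theta\xi+o(\theta),\qquad \beta_\theta Z_2=Z_2 .
\]

{\bf Proof.} We first use the Yamada--Watanabe argument to show that
\begin{equation}
P=\pi_0(M)*W^*(S)=\pi_T(M)*W^*(S').
\end{equation}
Let $P_0=W^*(\pi_0(M),S)$. In $P*_{P_0}P$ we have two copies $\pi_t,\tilde\pi_t$
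of each embedding, and they agree on $B$. By (5),
$X_t=X_0+S_t-\frac12\int_0^t\xi_r\,dr$, so
\[
X_t-\tilde X_t=-\frac12\int_0^t(\xi_r-\tilde\xi_r)\,dr .
\]
The integrand is continuous in $L^2$, and (4) gives
$\frac d{dt}|X_t-\tilde X_t|_2^2\leq K|X_t-\tilde X_t|_2^2$. Hence
$X_t=\tilde X_t$, which means that $X_t\in P_0$. Thus $P=P_0$. We also have
\[
X_t=X_T-(S'_T-S'_t)-\frac12\int_t^T\xi_r\,dr,
\]
so the same argument, run backwards from $T$, proves the second equality in (6).

By (6) there is an automorphism $\beta$ of $P$ with $\beta\pi_0=\pi_T$ and
$\beta S_t=S'_t$. Take $T=\theta^2$. Choosing an orthonormal basis of $L^2[0,T]$
which starts with the constant function, we identify $P$ with
$M*W^*(Z_1,Z_3,Z_4,\dots)$ so that $\pi_0$ is the inclusion and
$Z_1=S_T/\theta$. Extend $\beta$ to $\N$ by fixing $Z_2$. Then
\[
\beta X=X+\theta Z_1-\frac12\int_0^{\theta^2}\xi_r\,dr,\qquad
\beta Z_1=Z_1-\frac1\theta\int_0^{\theta^2}\xi_r\,dr .
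\]
Since $|X_r-X_0|_2\leq r^{1/2}$, fact (d) gives
$\sup_{r\leq\theta^2}|\xi_r-\xi|_2\to0$.\done

\section{Vector fields and automorphisms}

\subsection{Tangent and attainable fields}
Let $Y=(X,Z_1,Z_2)$ and $\tilde M=W^*(B,Y)\subset\N$. A {\it field} is a triple
$V=(V_0,V_1,V_2)$ of self-adjoint elements of $L^2(\tilde M)$. For
$Q\in B\langle Y\rangle$, let $dQ[V]$ be the derivative of $Q$ at $Y$ in the
direction $V$. We call $V$ {\it tangent} if $\tau(dQ[V])=0$ for all such $Q$. We
call $V$ {\it attainable} if there are automorphisms $\beta_\theta$
$(\theta>0)$ of $\N$, fixing $B$ pointwise, with
\[
|\beta_\theta Y-Y-\theta V|_2=o(\theta)\qquad(\theta\to0).
\]
Proposition 1.6 says that $(Z_1,-\xi,0)$ is attainable.

If $V$ is attained by $\beta_\theta$, telescoping gives
$\beta_\theta Q=Q+\theta\,dQ[V]+o(\theta)$. By dominated convergence,
\begin{equation}
\beta_\theta a=a+\theta\,\partial a\#V_0+o(\theta),\qquad a\in\A .
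\end{equation}
In particular attainable fields are tangent, and $\beta_\theta$ tends to the
identity pointwise on $L^2(\tilde M)$. It follows that $\beta_\theta^{-1}$
attains $-V$, and that $\beta_\theta\beta'_\theta$ attains $V+V'$ if
$\beta'_\theta$ attains $V'$. So the attainable fields form a real vector space.

By an {\it $M$-polynomial} we mean a sum of monomials
$m_0Z_{i_1}m_1\cdots Z_{i_k}m_k$, with $m_j\in M$ and $i_j\in\{1,2\}$, such that
the degrees $k$ are bounded and the products $\|m_0\|\cdots\|m_k\|$ are
summable. The next lemma is a variant of Voiculescu's exponentiation theorem
[22].

\stm{Lemma} {\it A tangent field $(0,E_1,E_2)$ in which $E_1,E_2$ are
$M$-polynomials is attainable.}

\pf We may take the expansions of $E_1,E_2$ to be formally self-adjoint. Let
$\mathcal D$ be the derivation of the algebra of $M$-polynomials with
$\mathcal DM=0$ and $\mathcal DZ_i=E_i$. We have $\tau(\mathcal DQ)=0$ for
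monomials with coefficients in $B\langle X\rangle$. By Kaplansky's theorem and
summability, this holds for all $M$-polynomials $Q$.

The equation $\dot z=E(z)$, $z(0)=(Z_1,Z_2)$, is a polynomial differential
equation in the Banach space $\tilde M^2$. It has a self-adjoint real-analytic
solution on an interval around $0$. For $r\geq1$, the $r$-th derivative of
$\tau(Q(z(t)))$ at $0$ is $\tau(\mathcal D^rQ)=0$. Hence $\tau(Q(z(t)))$ is
constant, and there are embeddings $\beta_t:\tilde M\to\tilde M$ which fix $M$
and send $(Z_1,Z_2)$ to $z(t)$. The path $s\mapsto\beta_t(z(s))$ solves the
equation with initial value $z(t)$, so $\beta_t\beta_{-t}=\id$ for small $t$.
Extend $\beta_t$ to $\N$ by fixing $Z_3,Z_4,\dots$\done

\stm{Proposition} {\it Let $a,b\in\A$ be unitaries and
$A=\frac12(a\ot b+b^*\ot a^*)$. Then the following field is attainable:}
\[
V_A=(A\#Z_1,\,-\eta_A,\,0).
\]

{\bf Proof.} Formula (3) shows that $\eta_A$ is self-adjoint. We first check
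that $V_A$ is tangent. Let $Q$ be a monomial. Compute
$\tau(dQ[(A\#Z_1,0,0)])$ by applying $\J(Z_1:W^*(M,Z_2))=Z_1$ to the inserted
$Z_1$, and compute $\tau(dQ[(0,\eta_A,0)])$ by applying (3) to the inserted
$\eta_A$. Each result is a sum over the pairs formed by an occurrence of $X$ and
an occurrence of $Z_1$ in $Q$. If such a pair cuts $Q$, up to cyclic
permutation, as $XQ'Z_1Q''$, then its contribution to either sum is
\[
\tfrac12\big(\tau(bQ')\tau(Q''a)+\tau(a^*Q')\tau(Q''b^*)\big).
\]
So the two sums are equal, and $V_A$ is tangent.

Let $C=Z_1+iZ_2$, a circular variable free from $M$. The variable $aCb$ is again
circular and free from $M$, so there is an automorphism $\gamma$ of $\N$ which
fixes $M$ and $Z_3,Z_4,\dots$ and sends $C$ to $aCb$. Take $\beta_\theta$ from
Proposition 1.6. Since $\gamma^{-1}C=a^*Cb^*$, formula (7) gives
\begin{align*}
\gamma\beta_\theta\gamma^{-1}X&=X+\theta\re(aCb)+o(\theta),\\
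\gamma\beta_\theta\gamma^{-1}C&=C-\theta a^*\xi b^*
+\theta\,\gamma\big((\partial(a^*)\#Z_1)Cb^*+a^*C(\partial(b^*)\#Z_1)\big)
+o(\theta).
\end{align*}
The term to which $\gamma$ is applied is an $M$-polynomial, and so is its image.
Average the field attained in this way with the one obtained from the pair
$(b^*,a^*)$. We get an attainable field
\[
V=\big(A\#Z_1,\;-\re(b\xi a)+E_1,\;E_2\big),
\]
where $E_1,E_2$ are $M$-polynomials. By (3), $\eta_A-\re(b\xi a)\in M$. Hence
$V_A-V$ is a tangent field of the form treated in Lemma 2.2. It is therefore
attainable, and so is $V_A$.\done

\section{Absorption of the free group factor}

\subsection{Words}
Multiplying $X$ by a constant only changes the value of $K$, so we may assume
$\|X\|<1$. Let $f(x)=x+i\sqrt{1-x^2}$. Then $v=f(X)$ is a unitary in $\A$. Put
\[
A_0=\tfrac i2(1\ot v-v^*\ot1),\qquad\delta=\partial_{A_0},\qquad\rho=\eta_{A_0}.
\]
The element $\rho\in L^2(M)$ is self-adjoint, and $\tau(\rho)=0$ by (3). Since
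$x=\frac12(f(x)+f(x)^{-1})$, we have the power series identity
\[
\frac{f(x)-f(y)}{x-y}\cdot\frac i2\big(f(y)-f(x)^{-1}\big)=if(y).
\]
Taking for $x$ and $y$ the left and right multiplications by $X$, we get
\begin{equation}
\delta v=i\,1\ot v,\qquad \partial v\#(A_0\#H)=iHv\quad(H\in\N).
\end{equation}

Let $\F$ be the free group on $x_1,\dots,x_\ell$, with identity $e$. Define
$c_g\in\R[\F]$ by $c_{x_j}=e$ and $c_{gg'}=c_g+g\,c_{g'}$. For the word
$w=x_1x_2\cdots x_\ell$ we have
\[
c_w=e+x_1+x_1x_2+\dots+x_1\cdots x_{\ell-1}.
\]
Given unitaries $b_1,\dots,b_\ell\in B$, we evaluate the elements of $\F$ at
$x_j=vb_j$, and we use the same letters for the resulting unitaries of $\A$. By
(8),
\[
\delta g=i\sum_kc_g(k)\,k\ot k^{-1}g,\qquad
\delta(g^{-1})=-i\sum_kc_g(k)\,g^{-1}k\ot k^{-1}.
\]

Let $A_g$ be the tensor of Proposition 2.3 for $a=ig$, $b=g^{-1}v$. Then
$A_g\#Z_1=A_0\#(gZ_1g^{-1})$, and $\partial_{A_g}Q=\sum Q_1g\ot g^{-1}Q_2$ when
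$\delta Q=\sum Q_1\ot Q_2$. Applying $\tau(\rho\,\cdot)=(\tau\ot\tau)\delta$ to
$gQg^{-1}$, we find
\begin{equation}
\eta_{A_g}=g^{-1}\Big(\rho-i\sum_{k\neq e}c_g(k)
\big(\tau(k)k^{-1}-\tau(k^{-1})k\big)\Big)g .
\end{equation}

The next lemma is taken from [15]. Its norms are those of $\ell^2(\F)$.

\stm{Lemma} {\it For every $\kappa>0$ there are $\ell$ and $h\in\R[\F]$ with
$|h|_2<\kappa$ and $|c_wh-e|_2<\kappa$.}

\pf In $L(\F)$ the element $c=c_w$ is the sum of $1$ and $\ell-1$ free Haar
unitaries. As $\ell\to\infty$, $\ell^{-1/2}c$ tends in $*$-distribution to a
circular variable, whose modulus has no atom at $0$. So the distribution of
$cc^*$ escapes to infinity. Let $\lambda=\kappa^{-2}$ and
$h_0=c^*(cc^*+\lambda)^{-1}$. Then $\|h_0\|\leq\kappa/2$, and
$1-ch_0=\lambda(cc^*+\lambda)^{-1}$ has $2$-norm less than $\kappa$ for large
$\ell$. Finally, approximate $(t+\lambda)^{-1}$ uniformly on the spectrum of
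$cc^*$ by a real polynomial.\done

\bs We shall use the following theorem of Popa ([16], [17]). If $B\subset M$ are
II$_1$ factors with $B'\cap M=\C$, and $Q$ is a von Neumann subalgebra of the
ultrapower $M^\omega$ with separable predual, then $B^\omega$ contains a Haar
unitary free from $Q$.

\stm{Lemma} {\it Assume that $B$ is a $\mathrm{II}_1$ factor and
$B'\cap M=\C$. Let $u$ be a Haar unitary generating $W^*(Z_1)$, and let $\e>0$.
There are an automorphism $\alpha$ of $\N$, fixing $B$ pointwise, and a unitary
$w\in M$ such that}
\[
|\alpha X-X|_2<\e,\qquad|\alpha w-u|_2<\e .
\]

{\bf Proof.} Cut the circle into many equal arcs. By the Riemann--Lebesgue
lemma, for large $t$ the spectral projections of $e^{itZ_1}$ on these arcs have
nearly equal traces. Adjust them in $W^*(Z_1)$ to have exactly equal traces, and
map each of the corresponding sets isomorphically onto its arc. This gives
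$t\geq1$ and a Haar unitary $u_0$ generating $W^*(Z_1)$ with
$|e^{itZ_1}-u_0|_2<\e/2$. We fix $t$ and $u_0$.

Let $\kappa>0$ be small, and take $\ell,h$ from Lemma 3.2. For unitaries
$b_1,\dots,b_\ell\in B$, put
\[
H=\sum_gh(g)\,gZ_1g^{-1},\qquad H_w=\sum_g(c_wh)(g)\,gZ_1g^{-1},\qquad
\eta=\sum_gh(g)\,\eta_{A_g}.
\]
We claim that the $b_j$ can be chosen so that
\begin{equation}
|H|_2<\kappa,\qquad|H_w-Z_1|_2<\kappa,\qquad|\eta|_2<\kappa(1+|\rho|_2).
\end{equation}
Applying Popa's theorem $\ell$ times, we get free Haar unitaries in $B^\omega$
which are jointly free from $M$. Their products with $v$ on the left are again
free Haar unitaries, jointly free from $M$. Let $(b_j)$ run through sequences of
unitaries representing them. Along $\omega$ we then have, for all $k\neq e$,
\[
\tau(k)\to0,\qquad\tau(\rho k\rho k^{-1})\to\tau(\rho)^2=0 .
\]
For the second limit, approximate $\rho$ in $L^2$ by bounded elements. Since
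$Z_1$ is free from $M$, the inner product of $gZ_1g^{-1}$ and $g'Z_1g'^{-1}$ is
$|\tau(g^{-1}g')|^2$. All the sums are finite and fixed, so these facts and (9)
give
\[
|H|_2\to|h|_2,\qquad|H_w-Z_1|_2\to|c_wh-e|_2,\qquad|\eta|_2\to|h|_2\,|\rho|_2 .
\]
This proves the claim. We fix such $b_j$.

By Proposition 2.3, the field $\sum_gh(g)V_{A_g}=(A_0\#H,-\eta,0)$ is attained
by some family $\beta_\theta$. Let $\theta=t/m$ and $\beta=\beta_\theta$. Since
$\beta$ is isometric and $|A_0\#H|_2\leq|H|_2$, we have, uniformly for $j\leq m$
as $m\to\infty$,
\[
|\beta^jX-X|_2\leq t|H|_2+o(1),\qquad|\beta^jZ_1-Z_1|_2\leq t|\eta|_2+o(1).
\]
By (7) and (8), $\beta x_j=x_j+i\theta Hx_j+o(\theta)$. Multiplying these,
$\beta w=w+i\theta H_ww+o(\theta)$, so that
\[
|\beta w-e^{i\theta Z_1}w|_2\leq\theta|H_w-Z_1|_2+o(\theta).
\]
Apply $\beta^j$ and use
$|e^{i\theta\beta^jZ_1}-e^{i\theta Z_1}|_2\leq\theta|\beta^jZ_1-Z_1|_2$. This
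gives
\[
|\beta^{j+1}w-e^{i\theta Z_1}\beta^jw|_2\leq
\theta\big(|H_w-Z_1|_2+t|\eta|_2\big)+o(\theta).
\]
Summing over $j<m$, we obtain
\[
|\beta^mw-e^{itZ_1}w|_2\leq t|H_w-Z_1|_2+t^2|\eta|_2+o(1).
\]
By (10), if $\kappa$ was chosen small and $m$ is large, then
$|\beta^mX-X|_2<\e$ and $|\beta^mw-u_0w|_2<\e$.

Finally, $uw^{-1}$ is a Haar unitary free from $M$, and together with $M$ it
generates $M*W^*(Z_1)$. So there is an automorphism $\gamma$ of $\N$ which fixes
$M$ and $Z_2,Z_3,\dots$ and sends $u_0$ to $uw^{-1}$. Take
$\alpha=\gamma\beta^m$.\done

\stm{Proposition} {\it Assume that $B$ is a $\mathrm{II}_1$ factor and
$B'\cap M=\C$. For every $\e>0$ there is an isomorphism $\varphi:M\to\N$ which
fixes $B$ pointwise and satisfies $|\varphi X-X|_2<\e$.}

\pf The embeddings $M\to\N$ which fix $B$ form a complete metric space for the
distance $|\pi X-\pi'X|_2$. Let $\mathcal E$ be the closure in this space of the
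restrictions of automorphisms of $\N$ fixing $B$. For $y\in\N$ and $r>0$, let
$\mathcal O(y,r)$ be the set of $\pi\in\mathcal E$ such that $|y-\pi(z)|_2<r$ for
some $z\in M$. It is open by (d). We show that it is dense. After composing with
an automorphism and changing $y$ accordingly, it is enough to show that the
inclusion lies in its closure.

Let $u_j$ be a Haar unitary generating $W^*(Z_j)$. Choose a polynomial $Q$ in
$u_1^{\pm1},\dots,u_n^{\pm1}$, with coefficients in $M$, such that
$|y-Q(u)|_2<r/2$. Divide the $Z_j$ with $j>n$ into $n$ infinite sets
$\mathcal Z_1,\dots,\mathcal Z_n$, and let $\kappa>0$. For $j=1,\dots,n$ in turn,
apply Lemma 3.3 in $W^*(M,Z_j,\mathcal Z_j)$, and extend the automorphism
$\alpha_j$ so obtained by fixing the other generators. By (d) we can arrange
that $|\alpha_jw_j-u_j|_2<\kappa$, and that $\alpha_j$ moves $X$, the
coefficients of $Q$ and $w_1,\dots,w_{j-1}$ by less than $\kappa$ in $2$-norm.

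Let $\alpha=\alpha_1\cdots\alpha_n$. Since $\alpha_i$ fixes $u_j$ for $i<j$, we
have $|\alpha w_j-u_j|_2\leq n\kappa$. Also $\alpha$ moves $X$ and the
coefficients of $Q$ by at most $n\kappa$. For small $\kappa$, therefore,
$|y-\alpha(Q(w_1,\dots,w_n))|_2<r$, and $\alpha|M$ is as close to the inclusion
as we wish. So $\mathcal O(y,r)$ is dense.

Let $y$ run through a countable $|\cdot|_2$-dense subset of $\N$, and $r$ through
the numbers $1/k$. By Baire's theorem the intersection of the sets
$\mathcal O(y,r)$ is dense in $\mathcal E$. An embedding in this intersection
has $|\cdot|_2$-dense range, so it is onto.\done

\bs To remove the assumption on $B$, we let only a corner of $X$ move.

\stm{Lemma} {\it Assume that $B$ is diffuse. Let $p\in B$ be a projection of
trace $\frac12$, and put $x=pXp$ and $B_0=W^*(B,X-x)$. Then $B_0'\cap M=\C$.
Moreover $pMp=W^*(pB_0p,x)$, and $x$ has curvature bounded below over $pB_0p$.}

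\pf The graph of the closure $\bar\partial$ is a closed subspace of
$L^2(M)\oplus(L^2(M)\ot L^2(M))$ which is invariant under conjugation by the
unitaries of $B$. It is therefore invariant under the projection onto the
$B$-central vectors. Since $B$ is diffuse, $L^2(M)\ot L^2(M)$ has no nonzero
$B$-central vector. Thus $(E_{B'\cap M}Q,0)$ lies in the graph for each
polynomial $Q$, and so $\bar\partial z=0$ for all $z\in B'\cap M$.

Now let $z\in B_0'\cap M$. Applying $\bar\partial$ to $z(X-x)=(X-x)z$ gives
\[
z\ot1-zp\ot p=1\ot z-p\ot pz .
\]
Multiplying the first leg by $1-p$, we get $(1-p)z\ot1=(1-p)\ot z$. Hence $z$ is
a scalar. In particular $B_0$ and $M$ are II$_1$ factors.

Since $M=W^*(B_0,x)$ and $x=pxp$, we have $pMp=W^*(pB_0p,x)$. The derivation
$\partial_{p\ot p}$ kills $B$ and $X-x$ and sends $x$ to $p\ot p$, and
$\eta_{p\ot p}=p\xi p$. By (3) and Kaplansky's theorem, the conjugate variable of
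$x$ over $pB_0p$, for the normalized trace $2\tau$, is $2p\xi p$.

Choose $2\times2$ matrix units in $B_0$ with $e_{11}=p$. They identify
$B_0\subset M$ with $M_2(pB_0p)\subset M_2(pMp)$. Two embeddings of $pMp$ which
agree on $pB_0p$ amplify to embeddings $\pi,\pi'$ of $M$ which agree on $B_0$,
and then $\pi X-\pi'X=\pi x-\pi'x$. So (4) for $X$ gives (4) for $x$, with $2K$
in place of $K$.\done

\stm{Theorem} {\it Let $M=W^*(B,X)$ have separable predual, where $B$ is diffuse
and $X=X^*$ has curvature bounded below over $B$. Then $M$ is a $\mathrm{II}_1$
factor, and for every $\e>0$ there is an isomorphism
\[
\varphi:M\longrightarrow M*\LF
\]
which is the identity on $B$ and satisfies $|\varphi X-X|_2<\e$.}

\pf By Lemma 3.5, $M$ is a II$_1$ factor and Proposition 3.4 applies to
$pB_0p\subset pMp$ and $x$. It gives an isomorphism $\psi:pMp\to pMp*\LF$ which
fixes $pB_0p$ and moves $x$ by less than $\e$. Then
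\[
\id\ot\psi:\ M=M_2(pMp)\longrightarrow M_2(pMp*\LF)
\]
fixes $B_0$ and moves $X$ by less than $\e$. By the compression formulas for free
products ([9, Theorem 1.2] and [23, Chapter 5]), $p(M*\LF)p$ is the free product
of its subalgebra $pMp$ with a copy of $\LF$. So $M_2(pMp*\LF)$ is isomorphic to
$M*\LF$ by a map which is the identity on $M$.\done

\stm{Corollary} {\it Let $n\geq2$, and let $X_1,\dots,X_n$ be bounded
self-adjoint variables whose conjugate variables satisfy $(1)$. Then
$M=W^*(X_1,\dots,X_n)$ is isomorphic to $M*\LF$, by isomorphisms which move the
$X_j$ arbitrarily little in $2$-norm. This holds in the following cases.}

(a) {\it The distribution solves the Schwinger--Dyson equations
\[
\tau(Q\,\mathcal D_jV)=(\tau\ot\tau)(\partial_jQ),\qquad1\leq j\leq n,\quad
Q\in\C\langle X_1,\dots,X_n\rangle,
\]
where $V$ is any self-adjoint polynomial and $\mathcal D_j$ is the cyclic
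derivative.}

(b) {\it The $X_j$ form a $q$-Gaussian system, with $-1<q<1$.}

\pf The variable $X_2$ has finite free Fisher information, so its distribution
has no atoms [21]. Hence $B=W^*(X_2,\dots,X_n)$ is diffuse, and Theorem 3.6
applies to $X_1$.

A monomial of degree $k$ in variables of norm at most $R$ is $kR^{k-1}$-Lipschitz
for the $2$-norm. So (1) holds if the $\xi_j$ are power series with radius of
convergence greater than $\max_j\|X_j\|$. In (a), $\xi_j=\mathcal D_jV$ is a
polynomial. In (b), Miyagawa and Speicher [14] showed that the $\xi_j$ are power
series with infinite radius of convergence.\done

\bs The equations in (a) are those satisfied by large $N$ limits of multi-matrix
models, including the low temperature ones studied in [11]. No uniqueness of the
solution is needed.

\stm{Corollary} {\it Let $X=(X_1,\dots,X_n)$ and $M$ be as in Corollary $3.7$.}

(a) {\it $M*A\cong M$ whenever $A$ is a free group factor or a hyperfinite
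algebra with separable predual. Two such factors $M_1,M_2$ are isomorphic as soon
as $M_1*\LF\cong M_2*\LF$.}

(b) {\it Let $Y$ be an $n$-tuple in $M*\LF$ and $\e>0$. There is an $n$-tuple
$\tilde Y$ in $M$, with the same $*$-distribution as $Y$, such that}
\[
\sum_j|X_j-\tilde Y_j|_2^2\leq\sum_j|X_j-Y_j|_2^2+\e .
\]

{\bf Proof.} For (a), use $\LF*A\cong\LF$ [9]. For (b), take
$\tilde Y=\varphi^{-1}(Y)$ and note that
$|X_j-\tilde Y_j|_2=|\varphi X_j-Y_j|_2$.\done

\bs Thus any coupling built from $X$ and free noise can be replaced by a transport
map, at an arbitrarily small extra cost. The free Ornstein--Uhlenbeck coupling
used in [2] is an example. For unrestricted couplings there are von Neumann
algebraic obstructions to the existence of maps [10].

\subsection{Remark.}
If $X$ is semicircular and free from $B$, then $\xi=X$ and (4) holds. So
Theorem 3.6 gives $B*L(\mathbb Z)\cong B*\LF$, by an isomorphism fixing $B$, for
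every diffuse $B$ with separable predual. The case $B=L(\mathbb Z)$ is the theorem of [15]. The same example shows that the
hypothesis of Theorem 3.6 is also necessary: an algebra with separable predual
is isomorphic to its free product with $\LF$ if and only if it is generated by a
diffuse subalgebra and one self-adjoint variable with curvature bounded below
over it.

The curvature bound was used only to prove (6), that is, to show that the
diffusion of Proposition 1.5 is a function of its starting point and its noise.
That diffusion exists whenever the free Fisher information is finite. We do not
know whether $M\cong M*\LF$ holds in this generality.

\bs\bs\begin{center}{\bf References}\end{center}
\begin{description}
\item{[1]} Austin, T. Measure concentration and the weak Pinsker property.
{\it Publ. Math. IH\'ES} {\bf 128} (2018), 1--119.

\item{[2]} Biane, P., Voiculescu, D. A free probability analogue of the
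Wasserstein metric on the trace-state space. {\it Geom. Funct. Anal.} {\bf 11}
(2001), 1125--1138.

\item{[3]} Dabrowski, Y. A note about proving non-$\Gamma$ under a finite
non-microstates free Fisher information assumption. {\it J. Funct. Anal.}
{\bf 258} (2010), 3662--3674.

\item{[4]} Dabrowski, Y. A non-commutative path space approach to stationary
free stochastic differential equations. arXiv:1006.4351.

\item{[5]} Dabrowski, Y. A free stochastic partial differential equation.
{\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 50} (2014), 1404--1455.

\item{[6]} Dabrowski, Y., Guionnet, A., Shlyakhtenko, D. Free transport for
convex potentials. {\it New Zealand J. Math.} {\bf 52} (2021), 259--359.

\item{[7]} Dabrowski, Y., Ioana, A. Unbounded derivations, free dilations, and
indecomposability results for II$_1$ factors. {\it Trans. Amer. Math. Soc.}
{\bf 368} (2016), 4525--4560.

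\item{[8]} Duane, S., Kennedy, A.D., Pendleton, B.J., Roweth, D. Hybrid Monte
Carlo. {\it Phys. Lett. B} {\bf 195} (1987), 216--222.

\item{[9]} Dykema, K. Free products of hyperfinite von Neumann algebras and free
dimension. {\it Duke Math. J.} {\bf 69} (1993), 97--119.

\item{[10]} Gangbo, W., Jekel, D., Nam, K., Shlyakhtenko, D. Duality for optimal
couplings in free probability. {\it Commun. Math. Phys.} {\bf 396} (2022),
903--981.

\item{[11]} Guionnet, A., Maurel-Segala, \'E. Matrix models at low temperature.
arXiv:2210.05239.

\item{[12]} Guionnet, A., Shlyakhtenko, D. Free monotone transport.
{\it Invent. Math.} {\bf 197} (2014), 613--661.

\item{[13]} Jekel, D. Conditional expectation, entropy, and transport for convex
Gibbs laws in free probability. {\it Int. Math. Res. Not.} (2022), no.~6,
4514--4619.

\item{[14]} Miyagawa, A., Speicher, R. A dual and conjugate system for
$q$-Gaussians for all $q$. {\it Adv. Math.} {\bf 413} (2023), 108834.

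\item{[15]} OpenAI. An isomorphism of the free group factors. Preprint
(September 2026), {\tt github.com/openai/math}.

\item{[16]} Popa, S. Free-independent sequences in type II$_1$ factors and
related von Neumann algebras. {\it Ast\'erisque} {\bf 232} (1995), 187--202.

\item{[17]} Popa, S. Independence properties in subalgebras of ultraproduct
II$_1$ factors. {\it J. Funct. Anal.} {\bf 266} (2014), 5818--5846.

\item{[18]} Pratelli, A. On the equality between Monge's infimum and
Kantorovich's minimum in optimal mass transportation. {\it Ann. Inst. H.
Poincar\'e Probab. Statist.} {\bf 43} (2007), 1--13.

\item{[19]} Shlyakhtenko, D. Lower estimates on microstates free entropy
dimension. {\it Anal. PDE} {\bf 2} (2009), 119--146.

\item{[20]} Shlyakhtenko, D. On the II$_1$ factors of Fuchsian groups.
arXiv:2609.11074.

\item{[21]} Voiculescu, D. The analogues of entropy and of Fisher's information
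measure in free probability theory, V: noncommutative Hilbert transforms.
{\it Invent. Math.} {\bf 132} (1998), 189--227.

\item{[22]} Voiculescu, D. Cyclomorphy. {\it Int. Math. Res. Not.} (2002),
no.~6, 299--332.

\item{[23]} Voiculescu, D., Dykema, K., Nica, A. {\it Free Random Variables.}
CRM Monograph Series no.~1, American Mathematical Society, Providence, RI (1992).
\end{description}

\end{document}
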